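\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title{Vortex sheets and vorticity staircases in the steady inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theory of Prandtl and Batchelor predicts that a steady, slightly viscous planar flow organizes into cells of constant vorticity, which may be separated by vortex sheets. We prove that such limits of the Navier--Stokes equations occur, with no body force and with a domain and wall motion independent of the viscosity. The domain is a periodic channel containing finitely many flat blades. The slip on each boundary component is close to an arbitrary positive constant and obeys one scalar condition at each leading edge. The limit has a staircase of vorticities, with steps of any size, and a free vortex sheet behind each blade. All its constants are selected by a Feynman--Lagerstrom criterion for periodic internal layers, and the Bernoulli jump across each sheet is given by an exact formula. The proof rests on a relative entropy estimate for the full equations in von Mises coordinates, which closes at the critical scaling of the blade edges.
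\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\mathbb Z$ and fix heights $y_0<y_1<\dots<y_{N+1}$, with $N\ge1$. Put $I_0=I_{N+1}=\T$ and, for $1\le j\le N$, let $I_j=[a_j,b_j]$ be a proper arc with $a_j<b_j$. The sets $\Gamma_j=I_j\times\{y_j\}$ are the two walls of a channel and $N$ blades inside it. In $M=(\T\times(y_0,y_{N+1}))\setminus\bigcup_j\Gamma_j$ we consider
\begin{align}
u^\nu\cdot\nabla u^\nu+\nabla p^\nu&=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0 &&\text{in } M,\label{ns}\\
u^\nu&=(f_j^\pm(x),0) &&\text{on the upper/lower face of }\Gamma_j.\label{bc}
\end{align}
The pressure is periodic, so the smooth positive slip velocities $f_j^\pm$ are the only source of motion. On the walls $f_j^+=f_j^-$. On a blade the two faces may move differently, but only on a fixed closed arc $J_j$ in the interior of $I_j$.

Prandtl \cite{Pr} and Batchelor \cite{B1} argued that, as $\nu\to0$, the vorticity becomes constant in each region of closed streamlines. Feynman and Lagerstrom \cite{FL} and Wood \cite{Wo} determined the constant by asking that the surrounding boundary layer be periodic. Such layers were constructed by Kim \cite{Kim} on the disk and by Drivas, Iyer and Nguyen \cite{DIN} on general domains, for nearly compatible slip. The inviscid limit itself has been proved in the disk and the annulus by Fei, Gao, Lin and Tao \cite{FGLT1,FGLT2}, and in the periodic channel by Fei, Pan and Zhao \cite{FPZ} and Jia and Tao \cite{JT}. In the absence of a body force, all these limits are smooth and have a single value of the vorticity. Gui, Xie and Xu \cite{GXX} showed that this is forced whenever the limit is $C^2$ and the convergence is locally strong in $L^\infty\cap H^1$. They leave weaker limits open.

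The physical theory goes further. It predicts several cells with different vorticities, separated by free shear layers that collapse to vortex sheets. This is the picture behind Batchelor's model of wakes \cite{B2}, and it is the one proposed in \cite{DIN} for flows that do not form a single eddy. It is supported by formal asymptotics and computation, for example \cite{Ha,Mc}. To our knowledge it has not been derived from \eqref{ns} in any wall-driven flow.

\begin{question}
Can a fixed wall motion produce an inviscid limit with several vorticities and free vortex sheets? If so, what selects the vorticities and the strengths of the sheets?
\end{question}

The selection takes place in thin layers. The fluid that leaves the trailing edge $b_j$ of a blade travels around the channel and returns to its leading edge $a_j$. Let $\eta$ be the stream function, measured from the blade in units of $\sqrt\nu$. The speed $Q(x,\eta)$ near this streamline should solve Prandtl's equation on \emph{both} sides of it, with a boundary condition on the blade only:
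\begin{equation}\label{layer}
Q_x=(Q^2/2)_{\eta\eta}\quad\text{in }(\T\times\R)\setminus(I\times\{0\}),\qquad Q(x,0\pm)=f^\pm(x)\quad\text{on } I.
\end{equation}
A \emph{layer} is a solution of \eqref{layer} that is bounded above and below by positive constants. We call the data on a blade \emph{admissible} if the fluid arrives at the leading edge with the speed of the blade:
\begin{equation}\label{adm}
Q(a-,0)=f^\pm(a).
\end{equation}
There is no condition on a wall. We write $\av{g}$ for the mean of $g$ in $x$, and $g^{\neq}=g-\av g$. The following is proved in \S\ref{sec:layer}.

\begin{thm}[Periodic internal layers]\label{thm1}
Problem \eqref{layer} has exactly one layer. It converges exponentially to constants $U^\pm$ as $\eta\to\pm\infty$, and
\begin{equation}\label{FLc}
(U^\pm)^2=\av{Q^2(\cdot,0\pm)},\qquad (U^+)^2-(U^-)^2=\frac1{2\pi}\int_I\big((f^+)^2-(f^-)^2\big)\,dx .
\end{equation}
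Moreover, the following hold on a blade, for any constant $V>0$.
\begin{enumerate}
\item[(a)] If $\|f^\pm-V\|_{C^1}\le\ve$ with $\ve$ small, then $f^\pm+t(b-x)$ is admissible for some $|t|\le\ve$.
\item[(b)] Every pair $(U^+,U^-)$ close enough to $(V,V)$ comes from admissible data that are as close to $V$ in $C^{10}$ as we wish.
\end{enumerate}
\end{thm}

On a wall, \eqref{FLc} is the Batchelor--Wood formula. Let $Q_j$ and $U_j^\pm$ belong to the data on $\Gamma_j$. Let $u^E=(u_1^E(y),0)$ be the shear flow that is affine in each cell $y_j<y<y_{j+1}$ and has the one-sided limits $u_1^E(y_j\pm)=U_j^\pm$. It is a weak Euler solution with constant pressure. With the convention $\omega=\p_yu_1-\p_xu_2$, its vorticity in the $j$-th cell is
\[
\omega_j=\frac{U_{j+1}^--U_j^+}{y_{j+1}-y_j}.
\]
It has a free vortex sheet of strength $U_j^+-U_j^-$ on $(\T\setminus I_j)\times\{y_j\}$. Our main result, proved in \S\ref{sec:main}, is that Navier--Stokes solutions converge to this flow.

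\begin{thm}[Inviscid limit to a staircase with vortex sheets]\label{thm2}
Fix $M$, the arcs $J_j$ and any numbers $V_0,\dots,V_{N+1}>0$. There are $\ve_0,\nu_0,C>0$ with the following property. If the data are admissible and $\|f_j^\pm-V_j\|_{C^{10}}\le\ve_0$, then for every $0<\nu\le\nu_0$ problem \eqref{ns}--\eqref{bc} has a solution $u^\nu\in H^1(M)$ with $C^{-1}\le u_1^\nu\le|u^\nu|\le C$ and
\begin{equation}\label{conv}
\|u^\nu-u^E\|_{L^1(M)}\le C\mu,\qquad \mu:=\nu^{1/4}|\log\nu|^{1/2}.
\end{equation}
In the $j$-th cell, $\omega^\nu\to\omega_j$ in $L^2_{\rm loc}$. The streamlines are graphs $y=Y(x,\psi)$. If $\psi_j$ is the value of the stream function on $\Gamma_j$, then
\begin{equation}\label{convlayer}
\sup_x|Y(x,\psi_j)-y_j|+\big\|u^\nu\big(x,Y(x,\psi_j+\sqrt\nu\,\eta)\big)-(Q_j(x,\eta),0)\big\|_{L^2_x(\T)}\le C\mu
\end{equation}
for $|\eta|\le\nu^{-1/4}$ (on the fluid side, if $\Gamma_j$ is a wall).
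\end{thm}

The $V_j$ are arbitrary, so the vorticities $\omega_j$ need not be close to one another and may have different signs. By \eqref{FLc}, the $j$-th sheet is present exactly when the two faces of the blade have different mean square speeds. Together with Theorem \ref{thm1}(b), we obtain a converse to the Prandtl--Batchelor law in this class.

\begin{cor}
Fix $M$ and a continuous positive profile that is affine in each cell. Every shear flow that is affine in each cell and uniformly close enough to this profile, with or without jumps, is the limit in $L^p(M)$, $p<\infty$, of solutions of \eqref{ns}--\eqref{bc} for slip data independent of $\nu$.
\end{cor}

\begin{rem}[Scope]
The sharp edges fix the points at which the sheets attach. No Kutta condition is imposed, and the flatness of the sheets is a conclusion. We do not treat sheets that separate from a smooth wall, and we do not claim uniqueness of $u^\nu$. By Theorem \ref{thm1}(a), admissibility costs one real parameter per blade. A formal calculation, not used below, suggests that it cannot simply be dropped. Without \eqref{adm} a Blasius-type sublayer forms. When $U^+\ne U^-$, its displacement resonates with the edge singularity of the outer flow and produces velocities of order $|\log\nu|$ at the leading edge.
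\end{rem}

The proofs in \cite{FGLT1,FGLT2,FPZ,JT} build high-order expansions and then invert a linearized operator, following the approach of Guo and Nguyen \cite{GN} for moving walls. Two features of the present problem obstruct this. First, a free layer can move, and a displacement of size $\sqrt\nu$ changes the velocity at leading order. Second, the outer correction has size $\sqrt{\nu/r}$ at distance $r$ from an edge. It is of order one in $\nu$ where $r\sim\nu$, so there is no power of $\nu$ to spare.

We deal with the first point by writing the full equations for the streamline height $Y$. Their inviscid part is then variational and translation invariant, which gives a relative entropy identity in the sense of Dafermos \cite{Da}. For the second point we work with the scale-invariant norm $\|\nabla^2(Y-Y^a)\|_{L^2}$, where $Y^a$ is a reference flow. The main new estimate is a gain of a quarter derivative in $x$, uniformly over streamlines (Lemma \ref{lem:quarter}). It replaces the Hardy inequality that a wall would provide. It also removes the logarithmic failure of the embedding $H^1\subset L^\infty$. The resulting a priori bound lets us continue solutions in $\nu$.

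\section{Derivation of the equations in von Mises coordinates}\label{sec:vm}

Write $u=(\psi_y,-\psi_x)$, so that $\omega=\Delta\psi$. A solution of \eqref{ns}--\eqref{bc} is a divergence-free field $u\in H^1(M)$ with traces \eqref{bc} such that
\begin{equation}\label{weak}
\nu\int_M\omega\,\Delta\chi+\int_M\omega\,u\cdot\nabla\chi=0\qquad\text{for all }\chi\in H^2(M)\text{ with }\nabla\chi\in H_0^1(M).
\end{equation}
A test function may take different constant values on different $\Gamma_j$. This expresses that the pressure is single valued. Solutions are smooth in $M$ and H\"older continuous up to each face (Appendix \ref{app}).

Suppose that $u_1$ has a positive lower bound. Then $(x,y)\mapsto(x,\psi)$ is a bi-Lipschitz map of $M$ onto the slit strip
\[
\Sigma=\big(\T\times(\psi_0,\psi_{N+1})\big)\setminus\bigcup_j\big(I_j\times\{\psi_j\}\big),
\]
with inverse $y=Y(x,\psi)$, $Y\in H^2(\Sigma)$. We have $u=(1,Y_x)/Y_\psi$. For a function $\chi(x,\psi)$, the chain rule gives $u\cdot\nabla\chi\,dx\,dy=\chi_x\,dx\,d\psi$ and
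\[
\Delta\chi=\cA\chi+\omega\chi_\psi,\qquad \cA=\p_x^2-2u_2\p_x\p_\psi+|u|^2\p_\psi^2 .
\]
From now on, derivatives and integrals refer to $(x,\psi)$ unless we say otherwise. Taking $\chi=Y$, and also computing directly, we get
\begin{equation}\label{vort}
\omega=-\frac{\cA Y}{Y_\psi}=-\p_xu_2+\p_\psi\frac{|u|^2}2=-\dv L'(\nabla Y),\qquad L(p)=\frac{1+p_1^2}{2p_2}.
\end{equation}
Let $\cT$ be the set of $\chi\in H^2(\Sigma)\cap W^{1,\infty}(\Sigma)$ with $\nabla\chi\in H_0^1(\Sigma)$. Then \eqref{weak} becomes
\begin{equation}\label{vm}
\nu\cV(Y;\chi)=\int L'(\nabla Y)\cdot\nabla\chi_x\quad(\chi\in\cT),\qquad \cV(Y;\chi):=\int\Big(\cA Y\,\cA\chi-\frac{(\cA Y)^2}{Y_\psi}\chi_\psi\Big).
\end{equation}
The coefficients of $\cA$ are understood as functions of $\nabla Y$. Formally, discarding $Y_x$ and the $x$-derivatives in $\cV$ leaves $\p_xu_1=\nu\p_\psi^2(u_1^2/2)$, which is \eqref{layer}.

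Put $\mathcal R(p,g)=L'(p+g)-L'(p)-L''(p)g=O(|g|^2)$. For bounded $H^1$ fields $p,g$ with $p_2$ and $p_2+g_2$ bounded below, integrating $\p_x\{L(p+g)-L(p)-L'(p)\cdot g\}$ gives the relative entropy identity
\begin{equation}\label{entropy}
\int\big(L'(p+g)-L'(p)\big)\cdot g_x=-\int\mathcal R(p,g)\cdot p_x .
\end{equation}

\section{Proof of Theorem \ref{thm1}: Periodic internal layers}\label{sec:layer}

Let $h=Q^2/2$, so that $h_x=Qh_{\eta\eta}$. This equation is uniformly parabolic with $x$ as time. We use the comparison principle, the strong maximum principle, Harnack's inequality and the interior and boundary Schauder estimates \cite{Li}. We treat a blade; a wall is the same argument without edges.

\emph{Existence.} Start from a profile at $x=b$. Solve the Cauchy problem on $\R$ up to $x=a+2\pi$, and then the two Dirichlet problems on the half-lines up to $x=b+2\pi$. This period map preserves order and preserves the bounds $\min f^\pm\le Q\le\max f^\pm$. Its iterates, started from the constant $\min f^\pm$, increase to a fixed point.

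\emph{Limits.} For any layer, $\av h$ is bounded and affine on each half-line, hence constant there. By the maximum principle, the oscillation of $h$ over $\{\eta\ge R\}$ is attained on the circle $\eta=R>0$. Periodicity removes the time lag in Harnack's inequality, so the oscillation drops by a fixed factor from $R$ to $R+1$ when $R\ge1$. Thus $h$ converges exponentially to its mean, and likewise as $\eta\to-\infty$. This proves the first formula in \eqref{FLc}. The second follows because $Q(x,0+)=Q(x,0-)$ off $I$.

\emph{Uniqueness.} The function $Q^\Lambda(x,\eta)=\Lambda Q(x,\eta/\sqrt\Lambda)$ is a layer for the data $\Lambda f^\pm$. Let $Q_1,Q_2$ be layers for the same data. Then $Q_1\le Q_2^\Lambda$ for large $\Lambda$. Suppose this holds for some $\Lambda>1$. The inequality is strict on the blade. It is therefore strict at $x=a-$ by the strong maximum principle, and at $\eta=\pm\infty$ by \eqref{FLc}. So it holds at $x=a-$ and on the blade for a slightly smaller $\Lambda$, and then everywhere by comparison over one period. Hence $Q_1\le Q_2$, and by symmetry $Q_1=Q_2$. By uniqueness and compactness, $Q(a-,0)$ and $U^\pm$ depend continuously on the data.

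\emph{Parts} (a) \emph{and} (b). For $t=\ve$ the functions $f^\pm+t(b-x)$ are largest at $a$, so $Q(a-,0)$ is at most their value there. For $t=-\ve$ the inequality is reversed. This gives (a).

For (b), take a bump $\gamma\ge0$ supported in $J$ and the data $1+t(b-x)\pm s\gamma$, with $|s|\le s_0$ and $|t|\le s_0\|\gamma'\|_\infty$. The defect in \eqref{adm} has opposite signs for the two extreme values of $t$. By \eqref{FLc}, $\pm(U^+/U^--1)\ge cs_0$ when $s=\pm s_0$. By the Poincar\'e--Miranda theorem, every ratio $U^+/U^-$ within $cs_0$ of $1$ is attained by admissible data. The scaling $Q\mapsto Q^\Lambda$ preserves admissibility and adjusts $U^-$. \qed

\begin{lem}\label{lem:layer}
Suppose that the data are admissible and $\|f^\pm-V\|_{C^{10}}\le\ve$, with $\ve$ small. Let $s$ be the distance from $x$ to $\{a,b\}$, with $s=1$ on a wall. Then $|Q-V|\le\ve$ and, for $\pm\eta>0$ and $1\le2k+l\le10$,
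\[
|Q-U^\pm|\ls\ve e^{-c|\eta|},\qquad|\p_x^k\p_\eta^lQ|\ls\ve\,(s+\eta^2)^{(1-2k-l)/2}e^{-c|\eta|}.
\]
\end{lem}

\begin{proof}
Away from the edges this follows from the exponential convergence and the Schauder estimates. We claim that near an edge $h$ differs from its value at the edge by $O(\ve(s+\eta^2)^{1/2})$.

Upstream of $a$ the claim follows from interior estimates, and upstream of $b$ from boundary estimates on each face. Both hold up to and including the final time. Downstream of $a$, condition \eqref{adm} lets us compare with the barriers $h(a,0)\pm C\ve(|\eta|+x-a)$ on each half-line. Downstream of $b$ we use $h(b,0)\pm C\ve(\eta^2+K(x-b))^{1/2}$ with $K=2\sup Q$. This proves the claim. The lemma follows from the Schauder estimates on parabolic boxes of size $c(s+\eta^2)^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:main}

\subsection{Continuation and bootstrap}

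Constants may depend on $M$, the $J_j$, and the numbers $V_{\min}=\min(1,V_0,\dots,V_{N+1})$ and $V_{\max}=\max(1,V_0,\dots,V_{N+1})$. We write $\|\cdot\|$ for the norm of $L^2(\Sigma)$ and put
\[
\ve=\max_j\|f_j^\pm-V_j\|_{C^{10}},\qquad\delta=\ve+\nu^{1/4}.
\]

Let $u$ be a solution with $V_{\min}/2<u_1<2V_{\max}$. The gaps between the \emph{levels} $\psi_j$ are then bounded above and below. Let $z(\psi)$ be the distance to the nearest level. Let $\lambda=e^{-cz/\sqrt\nu}$, where $c>0$ may decrease from line to line. Define $V(\psi)>0$ and $H(\psi)$ by requiring that $V^2$ and $H$ be affine between consecutive levels, with $V(\psi_j)=V_j$ and $H(\psi_j\pm)=(U_j^\pm)^2/2$. Fix a cutoff $\vartheta$, equal to $1$ near $0$ and supported within half of the least possible gap. Define the composite speed $q>0$ by
\[
q^2=2H+\sum_j\vartheta(\psi-\psi_j)\Big(Q_j\big(x,\tfrac{\psi-\psi_j}{\sqrt\nu}\big)^2-(U_j^\pm)^2\Big),
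\]
where $\pm$ is the sign of $\psi-\psi_j$. Then $q$ is continuous in $\Sigma$ and equals $f_j^\pm$ on the faces. Let $s$ be as in Lemma \ref{lem:layer}, for the nearest level. That lemma gives, for $1\le k\le5$,
\begin{equation}\label{q}
|q-V|\ls\ve,\quad|(q-V)_\psi|\ls\ve\Big(1+\frac\lambda{\sqrt\nu}\Big),\quad|\p_x^kq|\ls\ve\lambda\Big(s+\frac{z^2}\nu\Big)^{\frac12-k},\quad\|q_x\|\ls\ve\nu^{1/4}.
\end{equation}
We measure the deviation of $u$ from $(q,0)$ by
\[
G=\nabla Y-(0,1/q)\in H_0^1(\Sigma),\qquad X(u)=\|G\|_\infty+\|\nabla G\|.
\]

\begin{prop}\label{prop}
There are $\sigma,C>0$ such that, for admissible data with $\delta\le\sigma$, every solution with $X(u)\le\sigma$ satisfies
\[
X(u)\le C\delta,\qquad\sup_\psi\|G^{\neq}(\cdot,\psi)\|_{L^2(\T)}\le C\nu^{1/4}.
\]
\end{prop}

The proposition is proved in \S\S\ref{sec:hardy}--\ref{sec:Z}. We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm2}]
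\emph{Existence.} Consider the following path of problems, indexed by $t\in[0,1]$. Start with viscosity $\nu_0$ and data $f_j^\pm/V_j$. Lower the viscosity to $\nu$. Then multiply the data on $\Gamma_j$ by a constant that moves from $1$ to $V_j$. By the scaling $Q\mapsto Q^\Lambda$, the data stay admissible. We take $\nu_0$ and $\ve_0$ so small that Proposition \ref{prop} applies, with $C\delta\le\sigma/2$, along the whole path.

All solutions along the path are bounded in $H^1$, by Hopf's argument. Indeed, extend $f_j^\pm$ to $\T$ so that they agree off $J_j$. Cut off the stream function $(y-y_j)f_j^\pm(x)$ at distance $\kappa$ from $\Gamma_j$. This gives a solenoidal extension $u^\flat$ of the data that is bounded uniformly in $\kappa$. By Poincar\'e's inequality near $\Gamma_j$, we have $|\int_M(v\cdot\nabla v)\cdot u^\flat|\ls\kappa\|\nabla v\|_{L^2}^2$ for $v\in H_0^1(M)$. For $\kappa\ll\nu$ the energy estimate for $v=u-u^\flat$ therefore closes, also when the nonlinearity is multiplied by a factor in $[0,1]$. The Leray--Schauder continuation theorem \cite{LS} now gives a set of solutions $(t,u)$ that is connected in $[0,1]\times H^1$ and meets both $t=0$ and $t=1$. By Appendix \ref{app}, $H^1$ convergence in this set implies uniform convergence.

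At $t=0$ the data have an extension $(1,0)+O(\ve)$ in $W^{1,\infty}(M)$. The energy estimate and Appendix \ref{app} then give $X(u)\le C(\nu_0)\ve$ for every solution. We reduce $\ve_0$ so that this is at most $\sigma$. The bound $X\le\sigma$ keeps $u_1$ in a compact subinterval of $(V_{\min}/2,2V_{\max})$, and $X$ is continuous in $(t,u)$ there. So $\{X\le\sigma\}$ is closed in the connected set, and it is open by Proposition \ref{prop}. Hence there is a solution at $t=1$ to which the proposition applies.

\emph{Selection.} It remains to bound $\av G=(0,\av{G_2})$. Since $G$ vanishes on $I_j\times\{\psi_j\}$, Proposition \ref{prop} gives
\begin{equation}\label{mean}
|\av{G_2}|\ls\nu^{1/4}+z^{1/2}.
\end{equation}
Let $z_0=C_0\sqrt\nu\,|\log\nu|$, with $C_0$ so large that $\lambda\le\nu$ for $z\ge z_0/2$. In this region $\|\omega\|_{L^2}\ls1$ and $\|(\nabla Y)^{\neq}\|_{L^2(\T)}\ls\nu^{1/4}$.

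We use a quantitative form of Batchelor's argument. In physical variables, multiply $u\cdot\nabla\omega=\nu\Delta\omega$ by $\theta(\psi)^2\omega$, where $\theta$ is a cutoff. The transport term integrates to zero, and we get
\begin{equation}\label{cacc}
\|\nabla\omega\|_{L^2(\tau\le z\le2\tau)}\ls\tau^{-1}\qquad(\tau\ge z_0).
\end{equation}
Taking $\chi=\chi(\psi)$ in \eqref{weak} shows that the flux of $\nabla\omega$ through each streamline between two levels is zero. That is, $\av{Y_\psi|u|^2\omega_\psi-Y_x\omega_x}=0$. Let $K=\av{|u|^2/2}$. By \eqref{vort}, $K''=\av{\omega_\psi}$. Therefore
\[
\av{Y_\psi|u|^2}K''=\av{Y_x\omega_x}-\av{(Y_\psi|u|^2)^{\neq}\,\omega_\psi},\qquad|K''|\ls\nu^{1/4}\|\nabla\omega\|_{L^2(\T)}\quad(z\ge z_0).
\]
Summing \eqref{cacc} over dyadic $\tau$ gives $\int_{z\ge z_0}z|K''|\,d\psi\ls\nu^{1/4}$. So on $[\psi_j+z_0,\psi_{j+1}-z_0]$ the function $K-H$ is within $O(\nu^{1/4})$ of the affine function with the same end values. On this interval
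\[
K=\tfrac12\big((2H)^{-1/2}+\av{G_2}\big)^{-2}+O(\nu^{1/4}),
\]
so the end values are $O(\mu)$ by \eqref{mean}. It follows that $\av{G_2}=O(\mu)$ on the interval, and hence everywhere by \eqref{mean}. We have proved
\begin{equation}\label{Gsmall}
\sup_\psi\|G(\cdot,\psi)\|_{L^2(\T)}\ls\mu .
\end{equation}

Let $Y^E(\psi)=y_0+\int_{\psi_0}^\psi(2H)^{-1/2}$. By \eqref{Gsmall}, $|Y-Y^E|\ls\mu$ uniformly, and in particular $Y^E(\psi_j)=y_j+O(\mu)$. As a function of $y=Y^E(\psi)$, the speed $\sqrt{2H}$ is affine between these heights and has the one-sided limits $U_j^\pm$. Hence $|\sqrt{2H}-u_1^E(Y)|\ls\mu$ outside a set $\{z\ls\mu\}$. Since $u=(q,0)+O(|G|)$, with $q=\sqrt{2H}+O(\lambda)$ and $q=Q_j+O(|\psi-\psi_j|)$, we obtain \eqref{conv} and \eqref{convlayer}. The convergence of the vorticity follows from \eqref{conv}, \eqref{cacc} and Rellich's theorem.
\end{proof}

\subsection{Hardy estimates}\label{sec:hardy}

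From now on $u$ satisfies the hypotheses of Proposition \ref{prop}. Implicit constants do not depend on the small number $\sigma$.

Let $\beta(\psi)$ be $\av{G_2}$ minus its piecewise affine interpolant at the levels. Then
\begin{equation}\label{beta}
\|\beta'\|\ls\|\nabla G\|\le\sigma,\qquad|\beta|\ls\sigma z^{1/2}.
\end{equation}
Let $r$ be the distance in $\Sigma$ to the nearest edge $(a_j,\psi_j)$ or $(b_j,\psi_j)$. Let $\rho(x)$ be $\nu$ plus the distance from $x$ to the set of all $a_j$ and $b_j$. Put
\[
d^2=\rho+\frac{z^2}\nu,\qquad w=\nu(1+|\beta'|^2)+\frac1{d^2(1+z/\sqrt\nu)},\qquad w_o=\frac{\sqrt\nu}{(\rho+z)^{3/2}} .
\]
We shall use the elementary inequalities
\begin{equation}\label{elem}
\lambda+\lambda/d+\nu^2(\rho+z)^{-3}\ls w,\qquad\text{and, for }r\ge\nu/4,\quad\rho+z\ls r,\quad r+d^2\ls s+z^2/\nu .
\end{equation}

Let $P_n$, $n\ge0$, be the projection onto the $x$-frequencies $2^n\le|k|<2^{n+1}$. Define
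\[
|g|_n=\sup_\psi\|P_ng(\cdot,\psi)\|_{L^2(\T)},\qquad[g]^2=\sum_n2^{n/2}|g|_n^2,\qquad\tn g^2=\nu\|\nabla g\|^2+\sqrt\nu\,[g]^2 .
\]
Functions in $H_0^1(\Sigma)$ belong to $H^1$ of the whole strip and vanish on the walls. For such functions
\begin{equation}\label{high}
|g|_n^2\ls\|P_ng\|\,\|P_ng_\psi\|\ls2^{-n}\|P_n\nabla g\|^2,
\end{equation}
so $\tn g$ is finite. Below, $\tau\ls1$ runs over dyadic numbers, and
\[
m_g(\tau)=\sup_{x_0,\psi}\int_{|x-x_0|<\tau}|g^{\neq}(x,\psi)|^2\,dx .
\]

\begin{lem}\label{lem:hardy}
For $g\in H_0^1(\Sigma)$,
\begin{gather}
\sum_\tau\tau^{-1/2}m_g(\tau)\ls[g]^2\simeq\int_0^1\sup_\psi\|g(\cdot+t,\psi)-g(\cdot,\psi)\|_{L^2(\T)}^2\frac{dt}{t^{3/2}},\label{H1}\\
\sup_j\|g(\cdot,\psi_j)\|_{L^2(\T)}\ls[g],\qquad\int w|g|^2+\int w_o|g^{\neq}|^2\ls\tn g^2.\label{H2}
\end{gather}
\end{lem}

\begin{proof}
Bernstein's inequality gives $m_g(\tau)^{1/2}\ls\sum_n\min(1,(2^n\tau)^{1/2})|g|_n$. The $L^2(\T)$ norm of a difference of step $t$ is $\ls\sum_n\min(1,2^nt)|g|_n$. Its supremum in $\psi$ is $\gtrsim|g|_n$ when $2^nt\in[\frac12,1]$. These facts and Schur's test give \eqref{H1}.

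Since $g$ vanishes on $I_j\times\{\psi_j\}$, its mean on that level is controlled by $\|g^{\neq}\|_{L^2(\T)}\le[g]$. This gives the first bound in \eqref{H2}, and also $|\av g|^2\ls[g]^2+z\|\nabla g\|^2$. Direct integration shows that
\[
\int\sup_{\rho(x)\sim\tau}(w+w_o)\,d\psi\ls\sqrt\nu\,\tau^{-1/2},\qquad\int(w+w_o)\ls\sqrt\nu,\qquad\int wz\ls\nu .
\]
The first of these, with \eqref{H1}, controls $g^{\neq}$. The other two control $\av g$.
\end{proof}

\subsection{$Y^a$ estimates}

The layers displace the outer flow by $O(\sqrt\nu)$, and the reference flow must include this effect. The mean velocity is not yet known accurately, so we linearize the outer problem about the actual mean. Define
\[
1/\tilde q=1/q+\beta,\qquad A=L''(0,1/\tilde q)=\operatorname{diag}(\tilde q,\tilde q^3).
\]
The $x$-derivatives of $\tilde q$ obey the bounds in \eqref{q}. Choose constants $c_j$ with $c_{j+1}-c_j=\int_{\psi_j}^{\psi_{j+1}}(2H)^{-1/2}$. Let $Y^1$ minimize $\int A\xi\cdot\xi$, where
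\[
\xi=\nabla Y^1-(0,1/q),
\]
among the $H^1$ functions equal to $c_j$ on $I_j\times\{\psi_j\}$. In $\Sigma$ we then have
\begin{equation}\label{divcurl}
\p_\psi(\tilde q^3\xi_2)=-\p_x(\tilde q\xi_1),\qquad\p_\psi\xi_1=\p_x\xi_2+\p_x(1/q).
\end{equation}

\begin{lem}\label{lem:outer}
For every $R>0$, $\int_{r<R}|\xi|^2\ls\ve^2\nu R$. For $r\ge\nu/2$ and $k\le2$, $|\p_x^k\xi|\ls\ve\sqrt\nu\,r^{-1/2-k}$.
\end{lem}

\begin{proof}
For $\psi_j<\psi<\psi_{j+1}$ put
\[
Y^b=c_j+\int_{\psi_j}^\psi\frac1q-\frac{\psi-\psi_j}{\psi_{j+1}-\psi_j}\int_{\psi_j}^{\psi_{j+1}}\Big(\frac1q-\frac1{\sqrt{2H}}\Big).
\]
This function equals $c_j$ on the whole $j$-th level. By \eqref{q}, the field $\xi^b=\nabla Y^b-(0,1/q)$ satisfies $|\xi^b|\ls\ve\sqrt\nu\log(2+1/(\rho-\nu))$. Hence $W=Y^1-Y^b\in H_0^1(\Sigma)$ satisfies $\|\nabla W\|\ls\ve\sqrt\nu$.

Near an edge we need the sharp rate of decay, although $A$ varies on the scale $\sqrt\nu$. We use a differential inequality of Alt--Caffarelli--Friedman type \cite{ACF}. Put the edge at $x=0$. Replace $\psi$ by $y=\int_{\psi_j}^\psi d\psi'/\tilde q(0,\psi')$ and let $\alpha(y)=\tilde q(0,\psi)^2$. Since $|\tilde q(x,\psi)-\tilde q(0,\psi)|\ls|x|^{1/2}$, in a small disk $B_R$ of the $(x,y)$ plane, cut along the slit,
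\[
\dv(\alpha\nabla W)=\dv F,\qquad|F|\ls R^{1/2}|\nabla W|+|\xi^b| .
\]
By Lemma \ref{lem:layer} and \eqref{beta},
\[
|\alpha(y)-\alpha(0)|\ls|y|/\sqrt\nu+|y|^{1/2},\qquad|\alpha(y)-(U_j^\pm)^2|\ls e^{-c|y|/\sqrt\nu}+|y|^{1/2}.
\]
So on $\p B_R$ the function $\alpha$ differs in $L^1(d\theta)$ from a function $\alpha_0$, constant on each half circle, by at most $C\kappa(R)$, where
\[
\kappa(R)=R^{1/2}+\min(R/\sqrt\nu,\sqrt\nu/R),\qquad\int_0^1\kappa(R)\frac{dR}R\ls1 .
\]

Let $\theta\in(0,2\pi)$ be the angle from the slit. For $\phi\in H_0^1(0,2\pi)$, Poincar\'e's inequality on each half gives $\int\alpha_0\phi^2\le4\int\alpha_0\phi'^2$. The normalized first eigenfunction for the weight $\alpha$ is bounded, and so is its derivative. Inserting it in the last inequality, we get $\int\alpha\phi^2\le4(1+C\kappa)\int\alpha\phi'^2$ for all $\phi$.

Let $e(R)=\int_{B_R}\alpha|\nabla W|^2$. It follows that $\int_{\p B_R}\alpha W\p_RW\le(1+C\kappa)Re'$. Test the equation with $W$ on $B_R$, and use Young's inequality with weight $R^{1/2}$ on the terms containing $\xi^b$. For $R\le R_0$, with $R_0$ a small constant, this gives
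\[
e\le(1+C\kappa)Re'+CR^{-1/2}\int_{B_R}|\xi^b|^2+CR^{1/2}\int_{\p B_R}|\xi^b|^2\le(1+C\kappa)Re'+C\ve^2\nu R^{5/4}.
\]
Thus $(e/R)'\ge-C(\kappa/R)(e/R)-C\ve^2\nu R^{-3/4}$. Integrating down from $R_0$ gives $e(R)\ls\ve^2\nu R$, and the first assertion follows.

For the second, take a square of side $cr$ at distance $r\ge\nu/2$ from the edges. We may assume that it is centered on a level or that it meets no level. Let $\psi_*$ be its central height. On the square write
\[
\xi=\nabla\widetilde W+(\varsigma,0),\qquad\widetilde W=Y^1-\int_{\psi_*}^\psi\frac1q,\qquad\varsigma=\p_x\int_{\psi_*}^\psi\frac1q .
\]
If the square meets a slit or a wall, the latter crosses it completely and $\widetilde W$ is constant there. By \eqref{q} and \eqref{elem}, $|\p_x^kA|\ls r^{-k}$ and $|\p_x^k\varsigma|\ls\ve\sqrt\nu\,r^{-1/2-k}$ for $k\le4$. Differentiate $\dv(A\xi)=0$ in $x$ and apply Caccioppoli's inequality repeatedly. This gives $\|\p_x^k\xi\|_{L^2}\ls\ve\sqrt\nu\,r^{1/2-k}$ for $k\le4$ on a smaller square. By \eqref{divcurl} we also control one $\psi$-derivative of $\p_x^k(\xi_1-\varsigma)$ and of $\p_x^k(\tilde q^3\xi_2)$ for $k\le3$. The rescaled embedding $H^1_xH^1_\psi\subset L^\infty$, applied on each side of the level, finishes the proof.
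\end{proof}

We next restore the no-slip condition. Fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. Let $\ell(x)^2=\nu(x-a_j)(b_j-x)$ on a blade and $\ell^2=\nu$ on a wall. Next to each face put
\[
Y^c=-\xi_2(x,\psi_j\pm)\,\ell\,\zeta\big((\psi-\psi_j)/\ell\big)\qquad(x\in I_j),
\]
and put $Y^c=0$ elsewhere. On the part of its support where $r\ge\nu$ we have $z\ls\sqrt{\nu s}$ and $d^2\ls s\simeq r$. There Lemma \ref{lem:outer} gives
\begin{equation}\label{Yc}
|\nabla Y^c|\ls\ve\sqrt{\nu/s},\qquad|\p_x\nabla Y^c|\ls\ve\sqrt\nu\,s^{-3/2},\qquad|\nabla^2Y^c|\ls\ve/s .
\end{equation}
Finally, let $\Theta$ be a cutoff at scale $\nu$, equal to $1$ for $r\le\nu$ and to $0$ for $r\ge2\nu$. Near an edge of $\Gamma_j$ write $f_j$ for the common value of $f_j^\pm$, extended smoothly past the edge. Define
\[
Y^a=(1-\Theta)(Y^1+Y^c)+\Theta\Big(c_j+\frac{\psi-\psi_j}{f_j(x)}\Big),\qquad Z=Y-Y^a,
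\]
and put $\xi^a=\nabla Y^a-(0,1/q)$ and $D=\nabla^2Y^a-(1/V)'\,e_2\otimes e_2$.

\begin{lem}\label{lem:ref}
We have $Z\in\cT$ and
\[
|\xi^a|\ls\delta\sqrt{\nu/\rho},\qquad\|\nabla\xi^a\|\ls\delta,\qquad|\p_x\nabla Y^a|\ls\delta\min(w+w_o,1/\rho),\qquad\nu|D|^2\ls\delta^2w .
\]
\end{lem}

\begin{proof}
On each face $Y^a=c_j$ and $Y^a_\psi=1/f_j^\pm$, so $\nabla Z=0$ there. For $r\ge\nu$, Lemma \ref{lem:outer}, \eqref{divcurl} and \eqref{q} give
\[
|\p_x\xi|\ls\ve\sqrt\nu\,r^{-3/2},\qquad|q_x|\ls\ve\lambda/d,\qquad|\nabla\xi|\ls\ve\big(\sqrt\nu\,r^{-3/2}+\lambda r^{-1/2}+|\beta'|\big).
\]
With \eqref{Yc} and \eqref{elem}, this proves the pointwise bounds for $r\ge2\nu$. The $L^2$ bound there follows from \eqref{beta} and
\[
\int_{r>\nu}\big(\nu r^{-3}+\lambda^2r^{-1}\big)+\int_\nu^1s^{-2}\sqrt{\nu s}\,ds\ls1 .
\]
In $\nu\le r\le2\nu$ the two functions glued by $\Theta$ agree on the slit, and their gradients differ by $O(\delta)$. So they differ by $O(\delta\nu)$. Hence for $r\le2\nu$ we have $|\xi^a|\ls\delta$, $|\p_x\nabla Y^a|\ls\delta/\nu$ and $|\nabla^2Y^a|\ls\delta(1/\nu+|\beta'|)$. This region has area $O(\nu^2)$, and on it $\rho\simeq\nu$ and $w\gtrsim1/\nu$. The bounds follow.
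\end{proof}

In particular, $\|\nabla Z\|_\infty+\|\nabla^2Z\|\ls\sigma$. Put
\[
T=\tn{\nabla Z},\qquad\tilde p=\nabla Y^a+(0,\beta)=(0,1/\tilde q)+\xi^a,\qquad g=\nabla Y-\tilde p=\nabla Z-(0,\beta).
\]
Then $g\in H_0^1(\Sigma)$ and $g^{\neq}=\nabla Z^{\neq}$. The mean $\av{g_2}$ equals the interpolant of $\av{G_2}$ minus $\av{\xi_2^a}$. Since $G=\nabla Z+\xi^a$, Lemmas \ref{lem:hardy} and \ref{lem:ref} give
\begin{equation}\label{g}
\|\beta'\|+\|\nabla g\|\ls\|\nabla^2Z\|+\delta,\qquad\sup|\av g|\ls[\nabla Z]+\delta\sqrt\nu,\qquad\int(w+w_o)|g|^2\ls T^2+\delta^2\nu .
\end{equation}
The last bound would fail for $\nabla Z$ in place of $g$. This is the reason for introducing $\beta$.

\subsection{Residual estimates}

\begin{lem}\label{lem:res}
For $\chi\in\cT$, the residual $R(\chi)=\nu\cV(Y^a;\chi)-\int L'(\tilde p)\cdot\nabla\chi_x$ satisfies
\[
|R(\chi)|\ls\delta\sqrt\nu\,\tn{\nabla\chi}.
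\]
\end{lem}

\begin{proof}
Define $E$ by $L'(\tilde p)=(0,-\tilde q^2/2)+A\xi+E$. The term $A\xi$ contributes nothing, because $\chi_x\in H_0^1(\Sigma)$. Thus
\[
R(\chi)=\nu\cV(Y^a;\chi)-\int\tilde q\tilde q_x\chi_\psi-\int E\cdot\nabla\chi_x .
\]

\emph{The term $E$.} Use a cutoff at scale $\nu$ to write $E=E_1+E_2$, with $E_1$ supported in $r\le3\nu$ and $E_2$ in $r\ge2\nu$. By Lemmas \ref{lem:outer} and \ref{lem:ref}, $\|E_1\|\ls\delta\nu$. So $E_1$ contributes at most $C\delta\nu\|\nabla^2\chi\|$. For $r\ge2\nu$ we have $E=A\nabla Y^c+\mathcal R((0,1/\tilde q),\xi+\nabla Y^c)$. Lemma \ref{lem:outer} and \eqref{Yc} then give
\[
|\p_xE_2|\ls\delta\big(\sqrt\nu\,d^{-3}+\nu(\rho+z)^{-2}\big),\qquad\int\sup_{\rho\sim\tau}|\p_xE_2|\,d\psi\ls\delta\nu/\tau .
\]
Since $\p_xE_2$ has mean zero, \eqref{H1} yields
\[
\Big|\int\p_xE_2\cdot\nabla\chi\Big|\ls\delta\nu\sum_{\tau\gtrsim\nu}\tau^{-1/2}m_{\nabla\chi}(\tau)^{1/2}\ls\delta\nu^{3/4}[\nabla\chi]\le\delta\sqrt\nu\,\tn{\nabla\chi}.
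\]

\emph{The viscous term.} The integrand of $\cV$ has the form
\begin{equation}\label{form}
F_2(\nabla Y,\nabla^2Y):\nabla^2\chi+F_1(\nabla Y,\nabla^2Y)\chi_\psi,
\end{equation}
where $F_i(p,P)$ is smooth in $p$, $F_2$ is linear in $P$, and $F_1$ is quadratic in $P$. Replace $(\nabla Y^a,\nabla^2Y^a)$ by $((0,1/q),P^q)$, where $P^q=(1/q)_\psi\,e_2\otimes e_2$. Put $\Xi=|\nabla^2Y^a-P^q|+|\xi^a||P^q|$. By \eqref{q} and Lemma \ref{lem:ref}, $\|\Xi\|\ls\delta$ and $\nu(|P^q|+|\nabla^2Y^a|)^2\ls w$. By \eqref{H2}, the error in $\nu\cV$ is at most
\[
C\nu\int\Xi\big(|\nabla^2\chi|+(|P^q|+|\nabla^2Y^a|)|\nabla\chi|\big)\ls\delta\sqrt\nu\,\tn{\nabla\chi}.
\]
With $h=q^2/2$, the new integrand is $-q_\psi\chi_{xx}-h_\psi(q\chi_\psi)_\psi$. Since $\chi_x\in H_0^1(\Sigma)$, we have $\int q_\psi\chi_{xx}=\int q_x\chi_{x\psi}$. After multiplication by $\nu$, this term obeys the required bound by \eqref{q}.

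Integrate the other term by parts between consecutive levels. On the faces $\chi_\psi=0$. Elsewhere on a level, the jump of $h_\psi$ is that of $H'$, which is bounded. By \eqref{H2}, the boundary terms are therefore $O(\nu[\nabla\chi])$, and $\nu[\nabla\chi]\le\delta\sqrt\nu\,\tn{\nabla\chi}$.

\emph{The layer term.} We are left with $\int(\nu qh_{\psi\psi}-\tilde q\tilde q_x)\chi_\psi$. Near the $j$-th level, \eqref{layer} gives $\nu qh_{\psi\psi}-h_x=(q-Q_j)(Q_j^2/2)_{\eta\eta}$, and $|q-Q_j|\ls z$. Also $\tilde q\tilde q_x=(\tilde q/q)^3h_x$, and $|\tilde q/q-1|\ls z^{1/2}$. The terms created by $\vartheta$ are exponentially small. Altogether, by Lemma \ref{lem:layer},
\[
|\nu qh_{\psi\psi}-\tilde q\tilde q_x|\ls\ve\nu^{1/4}\lambda\,(s+z^2/\nu)^{-1/2}.
\]
Since $\int\lambda(s+z^2/\nu)^{-1}\ls\sqrt\nu$ and $\lambda\ls w$, the Cauchy--Schwarz inequality and \eqref{H2} finish the proof.
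\end{proof}

\subsection{$Z$ estimates}\label{sec:Z}

Let $\Phi=L'(\tilde p+g)-L'(\tilde p)\in H_0^1(\Sigma)$. By \eqref{vm},
\begin{equation}\label{diff}
\nu\big(\cV(Y;\chi)-\cV(Y^a;\chi)\big)=\int\Phi\cdot\nabla\chi_x-R(\chi)\qquad(\chi\in\cT).
\end{equation}

\begin{lem}\label{lem:visc}
For $\chi\in\cT$,
\begin{align*}
\nu|\cV(Y;\chi)-\cV(Y^a;\chi)|&\ls\big(\sqrt\nu\,\|\nabla^2Z\|+\sigma T\big)\tn{\nabla\chi}+\nu\|\nabla^2Z\|^2\|\nabla\chi\|_\infty,\\
\nu\big(\cV(Y;Z)-\cV(Y^a;Z)\big)&\ge c\nu\|\nabla^2Z\|^2-C\sigma T^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $B$ be the linearization of $\cV$ at the shear flow with $Y_\psi=1/V$. With $\mathcal LZ=Z_{xx}+(V^2Z_\psi)_\psi$, it is
\[
B(Z,\chi)=\int\mathcal LZ\,(\chi_{xx}+V^2\chi_{\psi\psi})+2VV'\big(Z_x\chi_{x\psi}+V^2Z_\psi\chi_{\psi\psi}+\mathcal LZ\,\chi_\psi\big)+(VV')^2Z_\psi\chi_\psi .
\]
Both $\nabla Y$ and $\nabla Y^a$ are within $O(\sigma)$ of $(0,1/V)$. Put $S=\sigma+|D|$, and apply the mean value theorem to \eqref{form}, using $|\nabla Z|\ls\sigma$. We find that $\cV(Y;\chi)-\cV(Y^a;\chi)-B(Z,\chi)$ is bounded by a constant times
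\[
\int\big(S|\nabla Z|+\sigma|\nabla^2Z|\big)|\nabla^2\chi|+\big((S+S^2)|\nabla Z|+S|\nabla^2Z|+|\nabla^2Z|^2\big)|\nabla\chi| .
\]
We have $\nu S^2\ls\sigma^2w$ and $\nu S\ls\sigma w$. By \eqref{H2}, $\nu$ times this integral is at most
\[
C\sigma T\tn{\nabla\chi}+C\nu\|\nabla^2Z\|^2\|\nabla\chi\|_\infty .
\]
By Poincar\'e's inequality, $|B(Z,\chi)|\ls\|\nabla^2Z\|\|\nabla^2\chi\|$. This proves the first estimate.

For the second, note that $B$ does not couple $\av Z$ with $Z^{\neq}$. We have $\int V^2Z_{xx}Z_{\psi\psi}=\int V^2Z_{x\psi}^2+2VV'Z_xZ_{x\psi}$ and $\|\nabla Z^{\neq}\|\ls[\nabla Z]$. Hence
\[
B(Z^{\neq},Z^{\neq})\ge c\|\nabla^2Z^{\neq}\|^2-C[\nabla Z]^2 .
\]
Let $\phi=\av{Z_\psi}$. Between two levels $VV'$ is constant, and the integrand of $B(\av Z,\av Z)$ is
\[
V^4\phi'^2+6V^3V'\phi\phi'+5(VV')^2\phi^2=V^2\big((V\phi)'\big)^2+2VV'\,(V^2\phi^2)' .
\]
Since $\phi(\psi_0)=0$ and $|\phi(\psi_j)|\ls[\nabla Z]$, this gives $B(\av Z,\av Z)\ge c\|\phi'\|^2-C[\nabla Z]^2$. Finally, $\nu[\nabla Z]^2\le\sqrt\nu\,T^2\le\sigma T^2$.
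\end{proof}

The next lemma shows that the dissipation controls the whole norm $T$.

\begin{lem}\label{lem:quarter}
If $\sigma$ is small, then $T\ls\sqrt\nu\,(\|\nabla^2Z\|+\delta)$.
\end{lem}

\begin{proof}
Put $\Lambda=\sqrt\nu\,\|\nabla^2Z\|+\sigma T+\delta\sqrt\nu$. It suffices to show that $\nu^{1/4}[\nabla Z]\ls\Lambda$. The blocks with $2^n>1/\nu$ obey this bound by \eqref{high}, so we consider only $2^n\le1/\nu$.

Let $A_0=\operatorname{diag}(V,V^3)$, $\mathcal N=\Phi-A_0g$ and $\Omega=\dv\Phi$. On the whole strip,
\begin{equation}\label{ell}
\dv(A_0\nabla Z^{\neq})=\Omega^{\neq}-\dv\mathcal N^{\neq},\qquad Z^{\neq}=0\text{ on the walls}.
\end{equation}

\emph{Step 1: the term $\mathcal N$.} As a function of $(\tilde p,g)$, $\mathcal N$ has derivative $O(\sigma)$ in $g$ and $O(|g|)$ in $\tilde p$. By Lemma \ref{lem:ref}, $|\tilde p(x+t,\psi)-\tilde p(x,\psi)|\ls\delta\min(1,t/\rho)$. Moreover, $\int_0^1\min(1,t/\tau)^2t^{-3/2}dt\ls\tau^{-1/2}$. So \eqref{H1} and \eqref{g} give
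\begin{equation}\label{N}
[\mathcal N]^2\ls\sigma^2[g]^2+\delta^2\sum_\tau\tau^{-1/2}\big(m_g(\tau)+\tau\sup|\av g|^2\big)\ls\sigma^2[\nabla Z]^2+\delta^2\nu .
\end{equation}

\emph{Step 2: two bounds on $\Omega$.} We have $|\Omega|\ls|\nabla g|+(1+|D|+|\beta'|)|g|$. Therefore \eqref{g} and Lemma \ref{lem:ref} give
\begin{equation}\label{O1}
\sqrt\nu\,\|\Omega\|\ls\Lambda .
\end{equation}
Next, let $\chi\in\cT$ vanish near all levels, and suppose that its $x$-frequencies lie in the blocks with $2^n\le1/\nu$. By Bernstein's inequality,
\[
\|\nabla\chi\|_\infty\ls\nu^{-1/4}[\nabla\chi]\le\nu^{-1/2}\tn{\nabla\chi}.
\]
Then \eqref{diff}, Lemmas \ref{lem:res} and \ref{lem:visc}, and $\|\nabla^2Z\|\ls1$ give $|\int\Omega\chi_x|\ls\Lambda\tn{\nabla\chi}$. Let $\Lambda_n$ be the norm of this functional on those $\chi$ that lie in the $n$-th block. Since $\tn{\cdot}^2$ is additive over blocks, duality gives
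\begin{equation}\label{O2}
\sum_{2^n\le1/\nu}\Lambda_n^2\ls\Lambda^2 .
\end{equation}

\emph{Step 3: inversion.} Let $\mathcal G_k(\psi,\psi_*)$ be the Dirichlet Green function of $-\p_\psi V^3\p_\psi+k^2V$, for $k\ne0$. Fix $\psi_*$, and let $K_k(\psi)$ denote either $k\mathcal G_k$ or $\p_{\psi_*}\mathcal G_k$. Since $V$ is Lipschitz and positive, we have the standard bounds
\[
|\p_\psi^lK_k|\ls|k|^le^{-c|k||\psi-\psi_*|}\qquad(l\le2,\ \psi\ne\psi_*).
\]
Solve \eqref{ell} mode by mode. The contribution of $\mathcal N$ to $P_n\nabla Z(\cdot,\psi_*)$ consists of a bounded multiple of $P_n\mathcal N(\cdot,\psi_*)$ and of integrals with kernels $O(2^ne^{-c2^n|\psi-\psi_*|})$. By Minkowski's inequality, its $L^2(\T)$ norm is $O(|\mathcal N|_n)$. By duality, the norm of the contribution of $\Omega$ is controlled by the integrals
\[
\int\Omega\,\varphi,\qquad\varphi=\sum_{2^n\le|k|<2^{n+1}}\gamma_kK_k(\psi)e^{ikx},\qquad\sum|\gamma_k|^2=1 .
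\]

Let $\ell_n=(\nu2^{-n})^{1/2}\le2^{-n}$ be the layer thickness at this frequency. Let $\theta(\psi)$ be a cutoff at scale $\ell_n$ that vanishes within $\ell_n$ of $\psi_*$ and of the levels, and equals $1$ beyond distance $2\ell_n$ from them. Then
\[
\|(1-\theta)\varphi\|\ls\ell_n^{1/2}=\nu^{1/4}2^{-n/4}.
\]
The function $\chi=\p_x^{-1}(\theta\varphi)$ is of the type considered in Step 2, after taking real and imaginary parts. It satisfies
\[
\tn{\nabla\chi}\ls2^{-n}\big(\sqrt\nu\,\ell_n^{-3/2}+\nu^{1/4}2^{n/4}\ell_n^{-1}\big)\ls\nu^{-1/4}2^{-n/4}.
\]
These bounds are uniform in $\psi_*$, so
\[
2^{n/4}|\nabla Z|_n\ls2^{n/4}|\mathcal N|_n+\nu^{-1/4}\big(\sqrt\nu\,\|P_n\Omega\|+\Lambda_n\big).
\]
Square, sum over $n$, and use \eqref{N}, \eqref{O1} and \eqref{O2}. This gives $\nu^{1/4}[\nabla Z]\ls\Lambda$. Hence $T\ls\Lambda$, and for small $\sigma$ the term $\sigma T$ is absorbed.
\end{proof}

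\begin{proof}[Proof of Proposition \ref{prop}]
Take $\chi=Z$ in \eqref{diff}. Since $\nabla Z_x=g_x$ and $\tilde p_x=\p_x\nabla Y^a$, the identity \eqref{entropy}, Lemma \ref{lem:ref} and \eqref{g} give
\[
\Big|\int\Phi\cdot\nabla Z_x\Big|\ls\delta\int(w+w_o)|g|^2\ls\delta(T^2+\delta^2\nu).
\]
With Lemmas \ref{lem:res} and \ref{lem:visc}, we obtain
\[
\nu\|\nabla^2Z\|^2\ls\sigma T^2+\delta\sqrt\nu\,T+\delta^3\nu .
\]
For small $\sigma$, Lemma \ref{lem:quarter} now gives
\[
\|\nabla^2Z\|\ls\delta,\qquad[\nabla Z]\ls\delta\nu^{1/4}.
\]
Since $G=\nabla Z+\xi^a$, Lemma \ref{lem:ref} yields $\|\nabla G\|\ls\delta$ and the stated bound on $G^{\neq}$.

It remains to bound $\|G\|_\infty$. By \eqref{H1}, $\nu^{-1}m_{\nabla Z}(\nu)\ls\nu^{-1/2}[\nabla Z]^2\ls\delta^2$. Also $|\av{\nabla Z}|\ls\|\nabla^2Z\|\ls\delta$. So every arc of a streamline of horizontal length $2\nu$ contains a point where $|G|\ls\delta$. At that point $u=(V(\psi),0)+O(\delta)$.

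On a physical ball of radius $O(\nu)$, \eqref{q} gives
\[
\|\nabla u\|_{L^2}\ls\|\nabla G\|+\|q_x\|+\sqrt\nu\ls\delta .
\]
By \eqref{osc} below, $u$ oscillates by $O(\delta)$ on such a ball. Hence $u=(V(\psi),0)+O(\delta)$ everywhere, and $\|G\|_\infty\ls\delta$.
\end{proof}

\appendix

\section{H\"older estimates near a slit}\label{app}

Here we work in physical variables. The argument is Widman's hole filling \cite{Wi}.

\begin{lem}
Let $\Gamma$ be empty, a line or a half-line. Let $\phi\in H^2(B_2)$, with $\nabla\phi=0$ on $\Gamma$. Suppose that
\[
\int\nabla^2\phi:\nabla^2\chi=\int F\cdot\nabla\chi+\int F':\nabla^2\chi\qquad\text{for all }\chi\in H_0^2(B_2\setminus\Gamma).
\]
Then, for an absolute constant $\alpha>0$, the $C^\alpha(B_1)$ seminorm of $\nabla\phi$ is at most $C\mathcal M$, where $\mathcal M=\|\nabla^2\phi\|_{L^2}+\|F\|_{L^{3/2}}+\|F'\|_{L^\infty}$.
\end{lem}

\begin{proof}
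Fix a center in $B_1$, and let $e(R)=\int_{B_R}|\nabla^2\phi|^2$ for balls about it. Test with $\theta^2(\phi-l)$, where $\theta$ is a cutoff equal to $1$ on $B_R$ and supported in $B_{3R/2}$. If $\Gamma$ misses $B_{3R/2}$, let $l$ be the affine function closest to $\phi$ on the annulus $B_{2R}\setminus B_R$. Otherwise $\Gamma$ crosses $B_{2R}\setminus B_{3R/2}$, and we let $l$ be the constant value of $\phi$ on $\Gamma$. In both cases Poincar\'e's inequality holds on the annulus for $\phi-l$ and its gradient. This gives
\[
e(R)\le C\big(e(2R)-e(R)\big)+C\mathcal M^2R^{4/3}.
\]
Adding $Ce(R)$ to both sides and iterating gives $e(R)\ls\mathcal M^2R^{2\alpha}$. Morrey's lemma concludes the proof.
\end{proof}

Near $\Gamma_j$, let $u^\sharp$ be the field with stream function $(y-y_j)f_j^\pm(x)$. Its oscillation on a ball meeting $\Gamma_j$, and its gradient on each side, are $O(\ve)$. Away from the $\Gamma_j$ take $u^\sharp=0$. Apply the lemma to the stream function of $u-u^\sharp$, extended by a constant beyond a wall. The forcing terms are $\nu^{-1}u\cdot\nabla u$ and $\nabla u^\sharp$.

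For fixed $\nu$ we have $\|u\cdot\nabla u\|_{L^{3/2}}\ls\|u\|_{H^1}^2$. So solutions bounded in $H^1$ are bounded in $C^\alpha$ up to each face. If $|u|\ls1$, we instead rescale lengths by $\nu$, which makes the viscosity equal to one. For each fixed $K$, and uniformly in $\nu$, we obtain
\begin{equation}\label{osc}
\operatorname*{osc}_{B_{K\nu}\cap M}u\ls_K\|\nabla u\|_{L^2(B_{2K\nu}\cap M)}+\ve .
\end{equation}

\end{document}
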